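\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
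\DeclareMathOperator{\sign}{sign}

\title{Non--K\"ahler shrinking Ricci solitons in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Preface}

The perturbation technique of Secchi's thesis \cite{Se}, which comes from
\cite{AB,AMS}, has three stages. One writes down a family of approximate
solutions, solves the equation in the directions transverse to the family, and
computes the leading term of the finite dimensional problem that is left. Here we
apply it to an equation which the thesis does not consider. We obtain closed
four--dimensional shrinking Ricci solitons which are neither Einstein nor
K\"ahler and which violate the Hitchin--Thorpe inequality, together with complete
non--compact examples. The main results are Theorems \ref{th:compact} and
\ref{th:open}.

\section{The soliton equation}

A \emph{shrinking Ricci soliton} is a complete Riemannian manifold $(M,g)$ with a
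vector field $\xi$ such that
\begin{equation}\tag{RS}\label{eq:RS}
\cS(g,\xi):=\Ric(g)+\tfrac12\Lie_\xi g-\lambda g=0,\qquad \lambda>0 .
\end{equation}
These metrics shrink self--similarly under the Ricci flow and model its
singularities. If $M$ is closed (Perelman \cite{Pe}), or if the curvature is
bounded (Naber \cite{Na}), then $\xi$ can be replaced by a gradient.

Closed examples which are not Einstein were found by Koiso \cite{Ko}, Cao
\cite{Ca1} and Wang--Zhu \cite{WZ}. They are K\"ahler, and so are the non--compact
four--dimensional examples of Feldman--Ilmanen--Knopf \cite{FIK} and
Bamler--Cifarelli--Conlon--Deruelle \cite{BCCD}. Angenent and Knopf \cite{AK}
constructed non--K\"ahler asymptotically conical examples in dimensions five to
nine. Very recently, positive Einstein metrics were found on infinitely many
closed four--manifolds by Ozuch \cite{Oz}, Li--Sun \cite{LS}, Broder--Lafuente
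\cite{BL} and Chu--Stern \cite{CS}. Every closed oriented Einstein four--manifold
satisfies the Hitchin--Thorpe inequality $2e(M)\geq3|\sign(M)|$, where $e$ is the
Euler characteristic, and so does every del Pezzo surface. This leads to two
well--known questions, for which we refer to Cao's surveys \cite{Ca2,Ca3}.

\begin{description}
\item[(Q1)] \textsl{Is there a closed irreducible shrinking soliton which is
neither Einstein nor K\"ahler?}
\item[(Q2)] \textsl{Does the Hitchin--Thorpe inequality hold for closed
four--dimensional shrinking solitons?}
\end{description}

We show that the answer to (Q1) is yes, already in dimension four, and that the
answer to (Q2) is no.

\begin{theorem}\label{th:compact}
For every $\kappa>0$ there is $N_0$ with the following property. If $N\geq N_0$ and
\begin{equation}\tag{H}\label{eq:H}
|N+1-\ell(\ell+1)|\geq\kappa\sqrt N\qquad\text{for all integers }\ell\geq0,
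\end{equation}
then $\CP^2\#N\overline{\CP}{}^2$ carries a smooth gradient shrinking Ricci
soliton. The metric is not Einstein, not a product, and not K\"ahler for any
complex structure.
\end{theorem}

These manifolds have $2e-3|\sign|=9-N$. Large perfect squares satisfy
\eqref{eq:H} with $\kappa=1/2$. In general \eqref{eq:H} excludes a set of density
at most $\kappa$, so the conclusion holds for a set of integers $N$ of density one.
No arithmetic condition is needed in the non--compact case.

\begin{theorem}\label{th:open}
For every large $N$ there is a complete, simply connected, non--K\"ahler gradient
shrinking Ricci soliton of dimension four, with $b_2=N$, which is asymptotic to a
cone over $S^3/\Z_{N-1}$.
\end{theorem}

As far as we know, both statements are new.

The construction starts from a Gibbons--Hawking metric \cite{GH} with $N$ centres
on a circle. This metric and its dilates are Ricci--flat and asymptotic to a flat
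cone, so they nearly solve \eqref{eq:RS} when $\lambda$ is small. There is one
obstruction, in the direction of the dilations, and it is a negative multiple of
$\lambda$. In the middle of the circle we insert one Taub--NUT centre \emph{of the
opposite orientation}. This is a perturbation of size $\e=1/(N-1)$, and it changes
the obstruction into
\[
8\pi\e-A_N\lambda+o(\e),\qquad C^{-1}\leq A_N\leq C ,
\]
which has a positive zero. This gives Theorem \ref{th:open}. We then close the
conical end, very far away, by a bundle of cigar solitons over $S^2$.

Several ingredients come from earlier work. Instantons of opposite orientations
were glued together by Brendle and Kapouleas \cite{BK}, following a question of
Page. Obstructions to gluing in ALE spaces were studied by Biquard \cite{Bi} and,
for solitons and flows, by Deruelle and Ozuch \cite{DO}. The function $\varphi$ of
Section \ref{sec:mel} is the one used by Biquard and Hein \cite{BH}. For gluing
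with collapsed Gibbons--Hawking metrics see Foscolo \cite{Fo}. The model for the
cap is a Calabi--type soliton as in \cite{Ko,Ca1,FIK}. We handle its resonances by
a gap condition and an approximation of high order, as Malchiodi and Montenegro
\cite{MM} did for boundary layers.

\bigskip\noindent\textbf{Notation}
\begin{itemize}
\item $C$ and $c$ are positive constants independent of $N$, and $a\simeq b$ means
$ca\leq b\leq Ca$. The symbol $o(\cdot)$ refers to $N\to\infty$.
\item $\chi$ is a fixed smooth nondecreasing function, equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$.
\item $\Delta_Lh=\n^*\n h-2\mathring Rh+\Ric\circ h+h\circ\Ric$ is the Lichnerowicz
Laplacian, and $\Delta_f=\Delta-\n_{\n f}$.
\item $\bar h=h-\frac12(\tr h)g$ and $\beta h=-\dv\bar h$. Thus
$\Ric'(h)=\frac12\Delta_Lh-\frac12\Lie_{\beta h}g$ and
$\beta(\Lie_\eta g)=\n^*\n\eta-\Ric(\eta)$.
\item For $\hat g=g+h$, the DeTurck field
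$W^k=\hat g^{ij}(\hat\Gamma^k_{ij}-\Gamma^k_{ij})$ equals $-\beta h+h*\n h$, and
\begin{equation}\label{eq:exp}
\cS(g+h,\xi-W)=\cS(g,\xi)+P_{g,\xi}h+Q(h),\qquad
P_{g,\xi}h=\tfrac12\Delta_Lh+\tfrac12\Lie_\xi h-\lambda h .
\end{equation}
Here $Q(h)=h*\n^2h+\n h*\n h+\Rm*h*h$, with coefficients smooth in $h$. Any vector
field is allowed in \eqref{eq:RS}, so we never need to show that $W$ vanishes.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

\subsection{Gibbons--Hawking metrics}

Let $U>0$ be a function on a domain of $\R^3$, and let $\theta$ be a connection on
a circle bundle over it. We write $r=|x|$ and
\[
g[U,\theta]=U\,dx^2+U^{-1}\theta^2 .
\]
On $S^1$--invariant functions the Laplacian is $U^{-1}\Delta_x$, and the volume is
a constant multiple of $U\,dx$. If $d\theta=\pm*dU$, the metric is hyperk\"ahler
\cite{GH}. Changing the sign of $\theta$, assume $d\theta=*dU$. The forms
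$\omega_i=\theta\wedge dx_i-U*dx_i$ are parallel. The invariant two--forms of the
opposite duality are $\alpha=\theta\wedge a+U*a$, with $a$ a one--form on $\R^3$,
and $d\alpha=-\theta\wedge da+(U\dv a+2\,\de U\cdot a)\,dx$. Hence
\[
U|d\alpha|^2=U|d^*\alpha|^2=|Ta|^2,\qquad
Ta:=(\curl a,\ \dv a+2\,\de\log U\cdot a).
\]
The trace--free part of an invariant symmetric tensor $h$ is
$\sum_i\omega_i\circ\alpha_i$. We identify it with the $\R^3$--valued one--form
$a=(a_1,a_2,a_3)$. This identification multiplies pointwise norms by a constant.
Since the $\omega_i$ are parallel, $\Delta_L$ acts on each $\alpha_i$ as the Hodge
Laplacian. So for every compactly supported invariant function $\psi$,
\begin{equation}\label{eq:energy}
\int\big(|\de(\psi\tr h)|^2+|T(\psi a)|^2\big)dx\simeq
\int\psi^2\langle\Delta_Lh,h\rangle\,U\,dx+\int|\de\psi|^2|h|^2dx .
\end{equation}
The support of $\psi$ may contain poles of $U$ over which the metric closes
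smoothly. The gradient of $x_i$ is the generator of the circle action turned by
$\omega_i$, and $d(\theta/U)$ is the form $\alpha$ with $a=-d(1/U)$. Therefore
\begin{equation}\label{eq:transl}
\n^2(v\cdot x)\ \text{corresponds to a fixed nonzero multiple of}\
v\otimes d(1/U),\qquad v\in\R^3 .
\end{equation}

\begin{lemma}\label{lem:TN}
Let $U=c+1/(2r)$ with $c>0$, which gives the Taub--NUT space.
\begin{description}
\item[(i)] If $Ta=0$ on $\R^3\setminus\{0\}$ and $|a|\leq Cr^{-1/2}$, then $a$ is a
multiple of $d(1/U)$.
\item[(ii)] If $h$ is smooth and invariant, $\Delta_Lh=0$, and $h=O(r^{-\delta})$
at infinity for some $\delta>0$, then $\tr h=0$ and $a=v\otimes d(1/U)$ with
$v\in\R^3$.
\end{description}
\end{lemma}

\begin{proof}
(i) We have $a=d\psi$, where $\psi$ is bounded near $0$ and $O(r^{1/2})$ at
infinity. The second component of $Ta=0$ says that $U\psi$ is harmonic. So $U\psi$
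is a combination of $1$ and $1/r$.

(ii) The curvature is $O(r^{-3})$, so Kato's inequality gives
$\Delta_x|h|\geq-Cr^{-3-\delta}$ for large $r$. Comparison with
$r^{-1}-r^{-1-\delta}$ yields $h=O(r^{-1})$. Now \eqref{eq:energy} with $\psi\to1$
gives $\de\tr h=0$ and $Ta=0$, and (i) applies.
\end{proof}

\subsection{The approximate solution}

Let $\e=1/(N-1)$ and $p_j=(\cos\frac{2\pi j}N,\sin\frac{2\pi j}N,0)$ for
$j=1,\dots,N$. Put
\[
V=\sum_{j=1}^N\frac{\e}{2|x-p_j|},\qquad U_0=V-\frac{\e}{2r},\qquad
U=U_0+\big(1-\chi(8r)\big)\frac{\e}{r}.
\]
Then $U>0$ everywhere and $U_0>0$ for $r>\e$. Over
$\R^3\setminus\{0,p_1,\dots,p_N\}$ take the circle bundle with fibre
$\R/2\pi\e\Z$ and a connection with $d\theta=*dU_0$. It has degree $\pm1$ around
each puncture. Adding one point over each puncture gives a smooth four--manifold
$M$.

Near each puncture, $U$ is $\e/(2\,\mathrm{dist})$ plus a smooth function, and
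$\theta$ is the Hopf connection plus a smooth one--form on $\R^3$. As in the usual
Gibbons--Hawking construction, $g[U,\theta]$ is therefore smooth on $M$. For
$r\geq1/4$ it coincides with the hyperk\"ahler metric $g_0=g[U_0,\theta]$, which
is defined for $r>\e$.

The dihedral group $D_N\subset SO(3)$ of the polygon $\{p_j\}$ lifts to bundle
automorphisms that preserve $\theta$. The lifts form a compact group $G$ which
contains the circle action. \emph{All tensors on $M$ will be $G$--invariant.} We
shall use that $D_N$ fixes no nonzero vector, and that the stabilizer of $p_j$
fixes only the multiples of $p_j$.

For $r\geq2$ we have $U_0=1/(2r)+O(r^{-3})$ and $\theta=\theta_\infty+O(r^{-3})$,
where $\theta_\infty$ is $G$--invariant and $d\theta_\infty=*d(1/2r)$. The metric
$g_E=g[1/(2r),\theta_\infty]$ is the flat cone $\R^4/\Z_{N-1}$, with Euclidean
radius $\sqrt{2r}$ and Euler field $2r\de_r$. Also $|g_0-g_E|=O(r^{-2})$. Multiply
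the two remainders $O(r^{-3})$ by $1-\chi(2\e r)$, and call $g$ the resulting
modification of $g[U,\theta]$. Thus $g=g_E$ for $r\geq1/\e$. Our approximate
solutions are the pairs
\[
(g,\lambda Y),\qquad Y=\chi(r-1)\,2r\de_r,\qquad
\lambda\in I=[\e/\Lambda_0,\Lambda_0\e].
\]
The constant $\Lambda_0$ will be fixed in Section \ref{sec:mel}. All estimates are
uniform in $\lambda\in I$.

\subsection{Scales and norms}

Let $\tau$ be the distance from $x$ to the unit circle through the $p_j$, and
$\tau_*$ the distance to $\{p_j\}$. Put $\mu=\e/\log N$. Define
$\bar U=\log\frac2{\tau+\e}$ in the tube $\{\tau\leq\frac12\}$ and
$\bar U=1/(1+r)$ elsewhere. Comparing the sum $V$ with an integral, one finds in
the tube
\begin{equation}\label{eq:U}
U_0\simeq\bar U+\e/\tau_*,\qquad
|\de^iU_0|\leq C_i\,\tau_*^{-i}(1+\e/\tau_*)\quad(i\geq1),
\end{equation}
and $U_0(p_j+\mu z)/\log N\to\frac1{2\pi}+\frac1{2|z|}$. The natural length scales
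in $\R^3$ and in $M$ are
\[
\rho=\min\{r+\e,\ \tau_*+\mu\},\qquad s=\rho\,\bar U^{1/2}.
\]
Near any point $q$, the metric $s(q)^{-2}g$ has uniformly bounded geometry once
short fibres are unwrapped. Its limits as $N\to\infty$ are:
\begin{itemize}
\item a Taub--NUT space, if $r=O(\e)$ or $\tau_*=O(\mu)$;
\item a flat product $\R^3\times\R$, if $\e\ll r\ll1$ or $\mu\ll\tau_*\ll1$;
\item the Gibbons--Hawking metric of the potential $U_\infty$ of a uniformly
charged circle, if $\rho\simeq1$;
\item flat $\R^4\setminus\{0\}$, if $r\to\infty$.
\end{itemize}

Fix $\delta=1/100$. Let $w=\rho^{-\delta}$ for $r\leq2$, and
$w=\min\{r,N\}^{-3/4}$ for $r>2$. Let $|h|_{i}(q)$ be the scale--invariant
$C^{i,1/2}$ norm on the ball of radius $cs(q)$ around $q$. It controls
$|h|+s|\n h|+\dots+s^i|\n^ih|$. The Banach spaces $\cX$ and $\cY$ of invariant
symmetric tensors are defined by
\[
\|h\|_\cX=\sup w^{-1}|h|_2,\qquad \|S\|_\cY=\sup s^2w^{-1}|S|_0 .
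\]
Integrals of tensors over $\{r>\e\}$ are taken with respect to $dm=U_0\,dx$. In the
tube $s^{-2}U_0\leq C\tau_*^{-2}$, and
\begin{equation}\label{eq:ints}
\int_{\tau\leq1/2}s^{-2}dm\leq C\log N,\qquad
\int_{\tau\leq1/2}w^2s^{-2}dm\leq CN^{2\delta}.
\end{equation}

\begin{lemma}\label{lem:error}
$\|\cS(g,\lambda Y)\|_\cY\leq C\e$.
\end{lemma}

\begin{proof}
The term $\lambda(\frac12\Lie_Yg-g)$ is $O(\e(1+r)^{-2})$ and vanishes for
$r\geq1/\e$, so its norm is $O(\e)$. The Ricci tensor is supported in
$\{r\leq1/4\}$ and in $\{r\simeq N\}$. In the second region
$s^2|\Ric|_0\leq CN^{-2}\leq C\e w$. For $r\leq\e$, and for $1/8\leq r\leq1/4$,
the metric is $O(\e)$--close to a Ricci--flat one in the scaled norms.

For $\e\leq r\leq1/8$ we have $U=V+u$ and $d\theta=*d(V-u)$, with $u=\e/(2r)$. If
$d\theta=*B$, then in the natural orthonormal frame
\[
\Ric(g[U,\theta])=U^{-2}\mathcal A(\de^2U,\de B)+U^{-3}\mathcal Q(\de U,B),
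\]
where $\mathcal A$ is linear and $\mathcal Q$ is quadratic, both with constant
coefficients. The sum vanishes when $U$ is harmonic and $B=\pm dU$. Adding
constants to $U$ shows that each of the two terms then vanishes. So only the cross
term survives in our case, and $\Ric(g)=U^{-3}\de V*\de u=O(\e r^{-2})$. The same
bound holds for the scaled derivatives.
\end{proof}

\section{Invertibility of the linearized operator}\label{sec:inv}

The operator $P=P_{g,\lambda Y}$ has two nearly degenerate directions. One moves
the centres $p_j$ radially. The other is the tensor $g_E$ in the region
$r\simeq N$. For the first, let $Z$ be the trace--free tensor corresponding to
\[
\sum_jp_j\otimes d\big[\chi(|x-p_j|/\mu)\big],
\]
normalized by $\|Z\|_\cY=1$. For the second, let $Y_1=\e^{7/4}\chi'(\e r)Y$, so
that $\|\Lie_{Y_1}g\|_\cY\simeq1$. By symmetry, the single condition
$\int\langle h,Z\rangle\,dm=0$ implies
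\begin{equation}\label{eq:pin}
\int a_i\cdot d\big[\chi(|x-p_j|/\mu)\big]\,U_0\,dx=0\qquad\text{for all }i,j.
\end{equation}

We begin with an estimate near the circle. Let $\sigma=(\tau+\e)^{\delta/2}$, and
let $\|\cdot\|$ be the norm of $L^2(\R^3,dx)$. For $u$ supported in the tube,
\begin{equation}\label{eq:hardy}
\|\sigma u/\tau_*\|\leq C\|\sigma\,\de u\|.
\end{equation}
Indeed, on each normal disc, with coordinate $z$, one has
$\dv\big((|z|+\e)^{\delta-2}z\big)\geq\delta(|z|+\e)^{\delta-2}$. Integration by
parts gives \eqref{eq:hardy} with $\tau+\e$ in place of $\tau_*$. One concludes
with the three--dimensional Hardy inequality in the balls $B(p_j,\e)$.

\begin{lemma}\label{lem:ring}
Let $T$ be defined with $U_0$. For $N$ large, let $a$ come from a $G$--invariant
$C^1$ tensor supported in the tube, and assume \eqref{eq:pin}. Then
$\|\sigma\,\de a\|\leq C(\|\sigma Ta\|+\|a\|)$.
\end{lemma}

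\begin{proof}
The form $a$ is bounded and $\de a=O(1/\tau_*)$, so $a\in H^1(\R^3)$. The weight
$\sigma^2$ is in the Muckenhoupt class $A_2$, uniformly in $N$. Riesz transforms
are bounded on $L^2$ with such a weight \cite[Ch.~V]{St}, so
\[
\|\sigma\,\de a\|\leq C(\|\sigma\curl a\|+\|\sigma\dv a\|)
\leq C\|\sigma Ta\|+C\big\|\sigma|\de\log U_0|\,a\big\|.
\]
Suppose that, along a sequence $N\to\infty$, we have $\|\sigma\de a\|=1$ and
$\|\sigma Ta\|+\|a\|\to0$. It suffices to show that the last term above tends to
zero. Fix $R$ large.

The region $\tau_*\geq1/R$ contributes at most $C_R\|a\|\to0$. On
$R\mu\leq\tau_*\leq1/R$, \eqref{eq:U} gives $\tau_*|\de\log U_0|\leq C/\log R$. By
\eqref{eq:hardy}, this region contributes at most $C/\log R$.

The $N$ balls $\{\tau_*\leq R\mu\}$ contribute equally. Put
$\tilde a(z)=(N\mu)^{1/2}\e^{\delta/2}a(p_N+\mu z)$. On each fixed ball,
$\int(|\de\tilde a|^2+|\tilde a|^2|z|^{-2})$ is eventually bounded by a constant
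independent of the ball, and $T\tilde a\to0$ in $L^2$. A weak limit solves $Ta=0$
for a Taub--NUT potential and has $a/|z|\in L^2$. Interior estimates give
$|a|\leq C|z|^{-1/2}$. By Lemma \ref{lem:TN}(i) and \eqref{eq:pin}, the limit is
zero.

It follows that $\tilde a\to0$ in $L^2_{\rm loc}(|z|^{-1}dz)$. In other words, the
two--forms $\tilde\alpha_i$ tend to zero in $L^2_{\rm loc}$ on the rescaled
four--manifolds. So do $d\tilde\alpha_i$ and $d^*\tilde\alpha_i$. By ellipticity,
$\tilde\alpha_i\to0$ in $H^1_{\rm loc}$. The inequalities of Kato and Hardy now
give $\int_{|z|<R}|\tilde a|^2|z|^{-2}\to0$. Since
$\tau_*|\de\log U_0|\leq C$, the balls contribute $o(1)$. We finish by letting
$R\to\infty$.
\end{proof}

\begin{proposition}\label{prop:inv}
For $N$ large, $\lambda\in I$ and $S\in\cY$, there is a unique
$(h,\gamma,\nu)\in\cX\times\R^2$ such that
\begin{equation}\label{eq:lin}
Ph+\tfrac\gamma2\Lie_{Y_1}g-\nu Z=S,\qquad
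\int\langle h,Z\rangle\,dm=\int\chi'(\e r)\tr h\,dm=0 .
\end{equation}
It satisfies $\|h\|_\cX+|\gamma|+|\nu|\leq CN^{3\delta}\|S\|_\cY$. The solution
operator depends continuously on $\lambda$.
\end{proposition}

\begin{proof}
\step{1}{Reduction to a bound on $\sup|h|/w$.}
On $\{r\geq2/\e\}$, lifted to $\R^4$, the equation reads $-\frac12\Delta_fh=S$ in
Cartesian components, with $f=\lambda r$. Since $\Delta_f(1/r)=2\lambda/r$, the
weak maximum principle in $H^1(e^{-f})$ gives
\begin{equation}\label{eq:far}
\sup_{r\geq2/\e}|h|/w\leq C\sup_{r=2/\e}|h|/w+C\|S\|_\cY .
\end{equation}
Testing the equation with $Z$ and with $\Lie_{Y_1}g$ bounds $|\nu|+|\gamma|$ by
$C(\sup|h|/w+\|S\|_\cY)$. We claim that
\begin{equation}\label{eq:schauder}
\|h\|_\cX+|\gamma|+|\nu|\leq C\big(\sup|h|/w+\|S\|_\cY\big).
\end{equation}
For $r\leq CN$ this is the scaled elliptic Schauder estimate.

For larger $r$, choose Cartesian coordinates in which $\lambda=1$. The function
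$h(z/\sqrt{-2t})$, for $t<0$, solves a heat equation with right--hand side
$S(z/\sqrt{-2t})/(-t)$. On $\{1/2<|z|<2\}$, and for $-t$ below a small constant,
this right--hand side is bounded in $C^{1/2}$ with respect to $z$ by
$CN^{-3/4}\|S\|_\cY$, uniformly in $t$. The interior Schauder estimate for the
second spatial derivatives of a solution of the heat equation needs H\"older
continuity in space only \cite{Br}. Applied at all times up to $0$, it gives the
rest of \eqref{eq:schauder}.

To prove the estimate of the proposition, suppose that along a sequence
$N\to\infty$ we have $\sup|h|/w=1$ and $\|S\|_\cY\leq N^{-3\delta}$. By
\eqref{eq:far} there are points $q_N$ with $r\leq2/\e$ and
$|h(q_N)|\geq c\,w(q_N)$. We exclude each possible position of $q_N$.

\step{2}{The case $\rho(q_N)\simeq1$.}
Apply \eqref{eq:energy} to $g_0$ and to
\[
\chi_R=\chi(Rr)\big(1-\chi(r/R)\big),
\]
with $R$ fixed. The term $\nu Z$ drops out by orthogonality. The term $S$
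contributes $O(N^{-\delta})$, by \eqref{eq:ints}. The terms containing $\lambda$ or
$g-g_0$ contribute $o(1)$. Since $|h|\leq w$, we obtain
\begin{equation}\label{eq:small}
\limsup_{N\to\infty}\int\big(|\de(\chi_R\tr h)|^2+|T(\chi_Ra)|^2\big)dx
\leq C(R^{2\delta-1}+R^{-1/2}).
\end{equation}
Hence any limit of $h$ away from the origin and the circle has constant trace, and
solves $Ta=0$ for the potential $U_\infty$. The trace decays, so it is zero.

The bound $|a|\leq C\tau^{-\delta}$ shows that the periods around the circle
vanish. So $a_i=d\psi_i$ with $\dv(U_\infty^2\de\psi_i)=0$. Multiply by $\psi_i$
and integrate. There are no boundary terms at the origin or at the circle, since
$\psi_i$ is bounded there and $U_\infty=O(\log(1/\tau))$ near the circle. There is
none at infinity, where $U_\infty=O(1/r)$ and $\psi_i\de\psi_i=O(r^{-1/2})$. Thus
$a=0$, and this case does not occur.

\step{3}{The case $\tau_*(q_N)\to0$.}
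Apply Lemma \ref{lem:ring} and \eqref{eq:hardy} to $(1-\chi(4\tau))h$. Together
with \eqref{eq:small}, they give
\[
\int_{\tau<1/4}\sigma^2\tau_*^{-2}|h|^2dx\leq C .
\]
Write $\rho=\rho(q_N)$. By \eqref{eq:schauder}, $|h|\geq c\rho^{-\delta}$ on a set
of volume $c\rho^3$ near the projection of $q_N$. Rotations provide
$c\min\{N,1/\rho\}$ disjoint copies of this set. So the integral is at least
$c\rho^{-\delta}\min\{N\rho,1\}$. This tends to infinity, because $\rho\to0$ and
$\rho\geq\mu$.

\step{4}{The case $r(q_N)\to0$.}
Rescale by $s(q_N)$ and divide $h$ by $w(q_N)$. If $r(q_N)=O(\e)$, the limit
satisfies the hypotheses of Lemma \ref{lem:TN}(ii). The vector $v$ is invariant
under the limit of the groups $D_N$, so $v=0$. If $r(q_N)/\e\to\infty$, the
components of the limit are harmonic on $\R^3\setminus\{0\}$ and bounded by
$Cr^{-\delta}$, so they vanish.

\step{5}{The case $r(q_N)\to\infty$.}
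Rescale in the same way and lift to $\R^4\setminus\{0\}$. If $r(q_N)=o(N)$, the
limit is harmonic and bounded by $C|z|^{-3/2}$, so it vanishes.

If $r(q_N)\simeq N$, the limit is bounded by $C(1+|z|^{-3/2})$. Its singularity is
removable, and it solves $\Delta_fh=\gamma\,\Lie_{Y_1}g_E$ on $\R^4$. Here $f$ is a
positive multiple of $|z|^2$ and $Y_1$ is the rescaled field. Integrate the trace
against $e^{-f}$. Since $\int\dv Y_1\,e^{-f}=\int Y_1(f)\,e^{-f}>0$, we get
$\gamma=0$, and so $h$ is constant. The constant tensors invariant under the Hopf
circle are the Hermitian forms, $\R g_E\oplus\R^3$, and $D_N$ acts on $\R^3$ in the
standard way. Thus $h$ is a multiple of $g_E$, and the last condition in
\eqref{eq:lin} makes it zero. The estimate is proved.

\step{6}{Existence.}
Extend $f$ smoothly to $M$. Then $P+\frac12\Delta_f$ is a first order operator with
compact support, and $H^1(e^{-f})$ embeds compactly in $L^2(e^{-f})$. So
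\eqref{eq:lin}, with its two constraints and two multipliers, is a Fredholm
problem of index zero in $H^1(e^{-f})$. By Step 1, its weak solutions with
$S\in\cY$ lie in $\cX$. The estimate gives injectivity, and therefore existence.
Finally, the equation shows that $\frac12\Lie_Yh-h\in\cY$, so continuity in
$\lambda$ follows from the resolvent identity.
\end{proof}

\section{A Liapunov--Schmidt type reduction}\label{sec:LS}

From now on we write $\varsigma=N^{5\delta-1}$.

\begin{lemma}\label{lem:red}
For $N$ large there are $(h,\gamma,\nu)$, depending continuously on $\lambda\in I$,
such that $\hat g=g+h$ and $\hat\xi=\lambda Y+\gamma Y_1-W$ are smooth and
\begin{equation}\label{eq:red}
\cS(\hat g,\hat\xi)=\nu Z,\qquad \|h\|_\cX+|\gamma|+|\nu|\leq CN^{3\delta-1}.
\end{equation}
In particular $|h|_2\leq\varsigma$ everywhere. Moreover:
\begin{description}
\item[(i)] Proposition \ref{prop:inv} remains true with $P_{\hat g,\hat\xi}$ and
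$\Lie_{Y_1}\hat g$ in place of $P$ and $\Lie_{Y_1}g$;
\item[(ii)] $s^i|\n^ih|\leq C_iN^{-5/3}$ for $r\geq CN$ and every $i\geq0$.
\end{description}
\end{lemma}

\begin{proof}
By \eqref{eq:exp}, we must solve \eqref{eq:lin} with
\[
S=-\cS(g,\lambda Y)-Q(h)-\tfrac\gamma2\Lie_{Y_1}h .
\]
Since $\sup w=o(N^{2\delta})$, the last two terms have Lipschitz constant
$O(\varsigma)$ on the ball of radius $CN^{3\delta-1}$. We have
$N^{3\delta}\varsigma\to0$. By Lemma \ref{lem:error} and Proposition
\ref{prop:inv}, the problem is therefore a fixed point equation for a contraction
of this ball. Smoothness follows from elliptic regularity.

The operators in (i) differ from the original ones by $O(\varsigma)$ as maps from
$\cX\times\R^2$ to $\cY$, so a Neumann series proves (i).

For $r\geq2/\e$ we have $|h|_2\leq CN^{3\delta-7/4}\leq CN^{-5/3}$. In the
coordinates of Step 1 above, the components $\hat g_{ij}(z/\sqrt{-2t})$ solve the
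Ricci--DeTurck flow with flat background. Interior parabolic estimates give (ii).
\end{proof}

Thus $\hat g$ is a soliton as soon as the real number $\nu=\nu(\lambda)$ is zero.

\section{The finite dimensional equation}\label{sec:mel}

We compute $\nu$ by testing \eqref{eq:red} with the infinitesimal dilation of
$g_0$. In this section, derivatives and inner products refer to $g_0$, and
$\|\cdot\|_2$ is the norm of $L^2(dm)$. Put
\[
\varphi=\e\Big(\sum_j|x-p_j|-r\Big),\qquad k=g_0-\n^2\varphi .
\]
The function $\varphi$ is smooth on $\{r>\e\}\subset M$, and $\Delta\varphi=4$.
Since $g_0$ is Ricci--flat,
\[
\tr k=0,\qquad\dv k=0,\qquad\Delta_Lk=0,\qquad\n^*\n(\n\varphi)=0 .
\]
At infinity $\varphi=r+O(r^{-1})$, so $k=O(r^{-2})$. In the tube
$|\n\varphi|+s|\n^2\varphi|\leq C$. We use the cut--off $\chi_R$ with
$R=N^{1/10}$. On $\{1/R\leq r\leq1/2\}$, both $k$ and $\n k$ are bounded.

Define $A_N=\int\chi_R|k|^2dm$. Since $|k|^2=-\langle\n^2\varphi,k\rangle$,
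\begin{equation}\label{eq:A}
A_N=\int k(\n\varphi,\n\chi_R)\,dm=\int k(Y,\n\chi_R)\,dm+o(1).
\end{equation}
The decay of $k$ therefore gives $A_N\leq C$. If $e_0$ is the unit vertical vector,
\begin{equation}\label{eq:k00}
k(e_0,e_0)=1+\tfrac12U_0^{-2}\,\de\varphi\cdot\de U_0 .
\end{equation}
Because $\de V(0)=0$, this is $1+O(r)$ on $\{1/R\leq r\leq1/2\}$. Hence
$A_N\geq c$. These two bounds do not depend on $\Lambda_0$.

\begin{lemma}\label{lem:mel}
Uniformly in $\lambda\in I$,
\[
(1+o(1))\,\nu\int\langle Z,k\rangle\,dm=8\pi\e-A_N\lambda+o(\e).
\]
\end{lemma}

\begin{proof}
On the support of $\chi_R$ we have $\nu Z=\cS(g,\lambda Y)+Ph+Q(h)$. We pair each
term with $\chi_Rk$.

\step{1}{The left--hand side.}
On the part of $\supp Z$ near $p_j$ we have, with scaled derivatives,
\[
\varphi=\varphi(p_j)+c_N\,p_j\cdot(x-p_j)+O(\e\mu),\qquad
c_N=\e\sum_{i=1}^{N-1}\sin\frac{\pi i}{N}-\e\to\frac2\pi .
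\]
There $s^2\simeq\e\mu$, so $k=-c_N\n^2(p_j\cdot x)+O(1)$. By \eqref{eq:transl}, the
first term has size $\simeq1/\e$. It is asymptotically parallel to $Z$, with a
constant sign. Since $m(\supp Z)\simeq\e^2/(\log N)^2$,
\begin{equation}\label{eq:Zk}
\Big|\int\langle Z,k\rangle\,dm\Big|\simeq\|Z\|_2/\log N .
\end{equation}

\step{2}{The main term.}
By \eqref{eq:A} and $\tr k=\dv k=0$,
\[
\lambda\int\chi_R\langle\tfrac12\Lie_Yg-g,k\rangle\,dm=-A_N\lambda+o(\e).
\]
On the support of $\chi_R$, the Ricci tensor of $g$ vanishes for $r\geq1/4$. For
$1/R\leq r\leq1/4$ we have
\[
g-g_0=h_1+O(\e^2r^{-2}),\qquad h_1=\frac{U-U_0}{U_0}\,(g_0-2\,e^0\otimes e^0).
\]
The quadratic terms of $\Ric(g)$ contribute $O(\e^2R)$. The first derivatives of
the scalar factor cancel in $\beta h_1$, so $\beta h_1=O(\e/r)$. After an
integration by parts, $\Lie_{\beta h_1}g_0$ contributes $O(\e/R)$. Using
$\Delta_Lk=0$, we are left with
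\[
\tfrac12\int\langle h_1,\Delta_L(\chi_Rk)\rangle\,dm
=-\tfrac12\int_{r<1}\langle h_1,k\rangle\,\Delta_x\chi_R\,dx+o(\e).
\]
Where $r\simeq1/R$ we have $U_0\to\frac12$, so \eqref{eq:k00} gives
$\langle h_1,k\rangle=-(4+o(1))\,\e/r$. Also
$\int_{r<1}r^{-1}\Delta_x\chi_R\,dx=4\pi$. Therefore
\[
\int\chi_R\langle\Ric(g),k\rangle\,dm=8\pi\e+o(\e).
\]

\step{3}{The linear term.}
Using $\Delta_Lk=0$ again,
\[
\Big|\int\langle\Delta_Lh,\chi_Rk\rangle\,dm\Big|
\leq C\|h\|_\cX\,(R^{\delta-1}+R^{-7/4})=o(\e).
\]
The other parts of $Ph$ contain a factor $\lambda$ or $g-g_0$. They contribute
$O(\e\varsigma\log N)=o(\e)$.

\step{4}{A bound on the DeTurck field.}
The tensor $k$ has size $N$ near the $p_j$, so a direct estimate of the quadratic
term is not enough. We use the Bianchi identity. In the tube $g=g_0$, and
\eqref{eq:red} reads
\begin{equation}\label{eq:tube}
\Ric(\hat g)=\lambda\hat g+\tfrac12\Lie_W\hat g+\nu Z .
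\end{equation}
Applying the operator $\hat\beta$ of the metric $\hat g$ gives
\[
\hat\n^*\hat\n W-\Ric(\hat g)(W)=-2\nu\hat\beta Z .
\]
Test this with $\psi^2W$, where $\psi=1-\chi(4\tau)$. We have
$|\Ric(\hat g)|\leq C\varsigma s^{-2}$. Moreover, \eqref{eq:hardy} and Kato's
inequality give $\|\psi W/s\|_2^2\leq CN^{\delta}\|\hat\n(\psi W)\|_2^2$. So the
Ricci term can be absorbed. On the support of $\n\psi$ we have $W=O(\varsigma)$.
Thus
\begin{equation}\label{eq:W}
\|\n(\psi W)\|_2+\|\psi W/s\|_2\leq CN^{\delta}\big(\varsigma+|\nu|\,\|Z\|_2\big).
\end{equation}

\step{5}{The quadratic term.}
Let $K=(1-\chi(8\tau))\n\varphi$ and $k_1=\frac12\overline{\Lie_Kg_0}$. For
$\tau\leq1/8$ we have $k+k_1=-g_0$. Since $|Q(h)|\leq C\varsigma^2s^{-2}$,
\eqref{eq:ints} gives
\[
\int\chi_R\langle Q(h),k+k_1\rangle\,dm=O(\varsigma^2\log N)=o(\e).
\]
It remains to pair $k_1$ with
\[
Q(h)=\Ric(\hat g)-\Ric'(h)-\tfrac12\Lie_{W+\beta h}g_0-\tfrac12\Lie_Wh .
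\]
The second term contributes zero, by the linearized Bianchi identity. The third
contributes a multiple of $\int\langle W+\beta h,\n^*\n K\rangle\,dm$. This is
$O(\varsigma^2)$, because $\n^*\n K=0$ for $\tau\leq1/8$.

The first term would contribute zero, by the Bianchi identity, if $k_1$, the inner
product and the volume were all computed with $\hat g$. So its contribution is at
most $C\int|\Ric(\hat g)|\,(|h||\n K|+|\n h||K|)\,dm$. By \eqref{eq:tube}, the first
and fourth terms together contribute at most
\[
C\varsigma\int_{\tau\leq1/4}s^{-1}\big(\e+|\n W|+|W|/s+|\nu Z|\big)dm
\leq CN^{7\delta-1}\big(\varsigma+|\nu|\,\|Z\|_2\big).
\]
Here we used the Cauchy--Schwarz inequality, \eqref{eq:ints} and \eqref{eq:W}. By
\eqref{eq:Zk}, the last expression is
$o(\e)+o(1)\,|\nu\int\langle Z,k\rangle\,dm|$.
\end{proof}

We now fix $\Lambda_0$ so that $A_N/\Lambda_0\leq4\pi$ and
$A_N\Lambda_0\geq16\pi$ for all large $N$. Lemma \ref{lem:mel} and \eqref{eq:Zk}
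then give
\begin{equation}\label{eq:sign}
\nu(\lambda)\ \text{has opposite signs at the two ends of $I$, and there }
|\nu|\geq N^{-C}.
\end{equation}

\section{Closing the end}\label{sec:cap}

\subsection{The model}

Put $b=N+1$, $t=\lambda r$ and $y=b-t$. We multiply metrics by $b\lambda\simeq1$
and divide vector fields by the same number. The soliton constant becomes $1/b$,
and the end of $M$ is modelled on the pair $\mathbf e=(g_E,\n t)$, where $g_E$ is
the case $\phi=t$ of
\[
g_\phi=b\Big(\frac{dt^2}{2\phi}+2\phi\,\theta_\infty^2+\frac t2\,g_{S^2}\Big).
\]
The metric $g_\phi$ is K\"ahler, with K\"ahler form $b\,d(t\theta_\infty)$. The
two--form associated with $\Ric+\n^2t$ is
$d[(2-\phi'-\phi/t+\phi)\theta_\infty]$. So $(g_\phi,\n t)$ is a soliton when
$\phi'+\phi/t-\phi=2-t$. We choose the solution
\[
\phi=t-\frac{b^2}{t}\,e^{-y},\qquad b/5\leq t\leq b,
\]
and call the resulting soliton $\mathbf f=(g_F,\n t)$. We have $\phi(b)=0$ and
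$\phi'(b)=2-b=-1/\e$, while the fibres have period $2\pi\e$. Hence $g_F$ is smooth
on the disc bundle $D\to S^2$ obtained by collapsing the circles at $t=b$.

As $N\to\infty$, the fibres of $D$ converge to Hamilton's cigar $\Sigma$,
\[
g_\Sigma=\frac{dy^2}{2(1-e^{-y})}+2(1-e^{-y})\,d\vartheta^2,\qquad y\geq0,\quad
\vartheta\in\R/2\pi\Z .
\]
This is a steady soliton with potential $f=-y$ and Gauss curvature $e^{-y}$.

The horizontal directions of $D$ have length scale $\simeq N$. We use unit
horizontal frames to regard an $S^1$--invariant tensor on $D$ as a family,
parametrized by $\omega\in S^2$, of rotation invariant tensors on
$\Sigma\times\R^2$ which are constant along $\R^2$. A unit horizontal derivative
is $O(1/N)$ times a derivative in $\omega$. The connection coefficients which
involve horizontal directions are $O(1/N)$. Therefore, in these variables, the
operator $\cS$ near $\mathbf f$ has uniformly smooth coefficients. They differ by
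$O((1+y)/N)$ from those of the steady soliton operator $\cS_0$ on
$\Sigma\times\R^2$, in which $\omega$ is only a parameter.

We say that a tensor is in $\cB^m$ if, for every $\varkappa<1$, it is
$O(N^{-m}e^{-\varkappa y})$ together with all its derivatives along $\Sigma$ and in
$\omega$. For instance, $\mathbf f-\mathbf e\in\cB^0$ on $\{y\geq1\}$.

On a gradient soliton one has $P_{g,\n f}=-\frac12(\Delta_f+2\mathring R)$. We
denote the operator $\Delta_f+2\mathring R$ by $L$ on $D$ and by $L_0$ on
$\Sigma\times\R^2$. The Ricci tensor of the latter is $\br=e^{-y}g_\Sigma$.

\begin{lemma}\label{lem:cigar}
On rotation invariant tensors in $L^2(\Sigma,e^y)$, the kernel of $L_0$ is
$\R\br$, and $-L_0\geq c>0$ on $\br^\perp$. If $S\in\cB^m$ is orthogonal to $\br$
for each $\omega$, then $S=L_0v$ with $v\in\cB^m$.
\end{lemma}

\begin{proof}
At infinity $L_0$ is asymptotic to $2(\de_y^2+\de_y)$, so the essential spectrum of
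$-L_0$ is $[\frac12,\infty)$. On tensors $u\,g_\Sigma$ it acts as
\[
2(1-e^{-y})u''+2u'+2e^{-y}u .
\]
This operator has the positive null function $e^{-y}\in L^2(e^y)$, which is
therefore its simple ground state. On trace--free tensors of $\Sigma$ we have
$L_0=\Delta_f-2e^{-y}$. On mixed and horizontal tensors we have $L_0=\Delta_f$. On
these components $-L_0\geq0$, and an element of the kernel would be parallel, hence
not in $L^2(e^y)$. For the last claim, apply the maximum principle to the $L^2$
solution for large $y$, with the supersolutions $e^{-\varkappa y}$,
$0<\varkappa<1$, and then differentiate in $\omega$.
\end{proof}

\subsection{An approximation of arbitrary order}

For a $D_N$--invariant function $\zeta$ on $S^2$, let $\Phi_\zeta$ be the radial
diffeomorphism $t\mapsto e^{\zeta(\omega)}t$ of the cone. It commutes with $G$ and
preserves the Euler field. We use it to adjust the position of the cap. Put
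\[
\mathbf o_\zeta=\Phi_\zeta^*(\hat g,\hat\xi)-\mathbf e .
\]
Then $\cS(\mathbf e+\mathbf o_\zeta)=0$ on $\{t\geq b/5\}$ for every small $\zeta$.

Suppose that $\zeta=O(N^{-5/3})$ and $\zeta'=O(N^{-m})$, with $m\geq5/3$, together
with all their derivatives. By Lemma \ref{lem:red}(ii),
\begin{equation}\label{eq:o}
\mathbf o_\zeta=O(N^{-5/3}),\qquad
\mathbf o_{\zeta+\zeta'}-\mathbf o_\zeta
=(\zeta'g_E+b\,dt\,d\zeta',\,0)+O(N^{-m-5/3}),
\end{equation}
again with all derivatives in $y$ and $\omega$.

\begin{lemma}\label{lem:high}
For every $m$ there are $G$--invariant $\zeta=O(N^{-5/3})$ and
$\mathbf v\in\cB^{5/3}$, depending continuously on $\lambda$, such that the pair
\[
\mathbf p=\mathbf f+\chi(y)\,\mathbf o_\zeta+\mathbf v
\]
satisfies $\cS(\mathbf p)\in\cB^m$ on $D$.
\end{lemma}

\begin{proof}
For $y\geq2$ write $\mathbf p=\mathbf e+\mathbf o_\zeta+\mathbf l$, where
$\mathbf l=\mathbf f-\mathbf e+\mathbf v\in\cB^0$. Then
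\begin{equation}\label{eq:layer}
\cS(\mathbf p)=\int_0^1\cS'(\mathbf e+\mathbf o_\zeta+u\,\mathbf l)\,\mathbf l\,du .
\end{equation}
So $\cS(\mathbf p)$, and each term of its Taylor expansion in
$(\mathbf o_\zeta,\mathbf v)$, contains an exponentially decaying factor. For
$y\leq2$ decay is not an issue. Since $\cS(\mathbf f)=0$, the choice $\zeta=0$,
$\mathbf v=0$ gives $\cS(\mathbf p)\in\cB^{5/3}$.

Assume that $\cS(\mathbf p)\in\cB^m$ with $m\geq5/3$. Extend it in $y$ to all of
$\Sigma$ by a fixed linear extension operator. We add corrections
$\zeta'=O(N^{-m})$ and $\mathbf v'=(v',\eta')\in\cB^m$. By \eqref{eq:o} and
\eqref{eq:layer}, linearizing at $\mathbf f$ makes an error in $\cB^{m+5/3}$.
Replacing the coefficients by their limits makes an error in $\cB^{m+1}$. Hence
$\cS(\mathbf p)$ changes, modulo $\cB^{m+1}$, by
\[
\cS_0'(h',\eta')=-\tfrac12L_0h'+\tfrac12\Lie_{\eta'-\beta h'}\,g_{\Sigma\times\R^2},
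\qquad h'=\zeta'g_{\Sigma\times\R^2}+\chi(y)\,dy\cdot\upsilon+v''.
\]
Here $\upsilon$ is a covector on $\R^2$ proportional to $d\zeta'$, and $v''-v'$ is
an element of $\cB^m$ determined by $\zeta'$.

The tensor $h'$ is parallel up to terms in $\cB^m$. So we may take
$\eta'=\beta h'\in\cB^m$. Moreover,
\[
L_0h'=2\zeta'\br+L_0(\chi\,dy\cdot\upsilon)+L_0v'' .
\]
The middle term is a mixed tensor in $\cB^m$, so it is orthogonal to $\br$. Choose
$\zeta'(\omega)$ so that $\cS(\mathbf p)-\zeta'\br$ is orthogonal to $\br$. Lemma
\ref{lem:cigar} then gives $v''\in\cB^m$ with $L_0h'=2\cS(\mathbf p)$. The new
error lies in $\cB^{m+1}$. All these choices are equivariant and continuous, and
finitely many steps prove the lemma.
\end{proof}

\subsection{The spectral gap}

Let $D'=\{t\geq b/2\}\subset D$. In this subsection Sobolev norms refer to $g_F$
and to the weight $e^y$, and tensors are $S^1$--invariant.

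\begin{lemma}\label{lem:gap}
Assume \eqref{eq:H}, and let $\mathbf p$ be as in Lemma \ref{lem:high}. For $N$
large, $P_{\mathbf p}\colon H^1_0(D')\to H^{-1}(D')$ is invertible, and its inverse
has norm at most $CN^{3/2}$.
\end{lemma}

\begin{proof}
As an operator between these spaces, $P_{\mathbf p}+\frac12L$ has norm
$O(N^{-5/3})=o(N^{-3/2})$. The operator $L$ is self--adjoint and the curvature of
$g_F$ is bounded. So it is enough to show that all Dirichlet eigenvalues of $L$
have modulus at least $cN^{-3/2}$.

Let $-Lh=\varpi h$, with $\|h\|_{L^2}=1$ and $|\varpi|\leq1/N$. Then
$\|h\|_{H^1}\leq C$. Project orthogonally onto $\Ric=\Ric(g_F)$ on each fibre:
\[
h=u(\omega)\Ric+h^\perp .
\]
The group $SO(3)$ acts on invariant tensors and commutes with $L$ and with this
projection. So we may assume that $u$ is a spherical harmonic, of some degree
$\ell$.

\step{1}{We have $\|h^\perp\|_{L^2}=o(1)$.}
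Take a partition $\psi_1^2+\psi_2^2=1$ in the variable $y$, with $\psi_1=1$ for
$y\leq R$, $\psi_1=0$ for $y\geq2R$, and $|\psi_i'|\leq C/R$. The quadratic form
$q$ of $-L$ satisfies
\[
q(\psi_1h)+q(\psi_2h)\leq\varpi+CR^{-2}.
\]
Discard the horizontal derivatives in $q$. On the support of $\psi_2$, the
curvature is $O(e^{-R})$ and $\phi/b\simeq t/b\simeq1$. The inequality
$\int|v'|^2e^ydy\geq\frac14\int v^2e^ydy$ therefore gives
$q(\psi_2h)\geq c\|\psi_2h\|^2_{L^2}$ for large $R$. On the support of $\psi_1$,
the coefficients converge to those of $L_0$. By Lemma \ref{lem:cigar},
$q(\psi_1h)+o(1)$ controls the squared norm of the part of $\psi_1h$ orthogonal to
$\br$ on each fibre. Now $\Ric\to\br$ locally and $|\Ric|\leq Ce^{-y}$. The claim
follows on letting $N\to\infty$ and then $R\to\infty$.

\step{2}{The value of $\varpi$.}
On a gradient soliton with constant $1/b$ one has $L\Ric=\frac2b\Ric$. Put
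$\Lambda=2\ell(\ell+1)/b^2$. Then
\[
-L(u\Ric)=\Big(\Lambda-\frac2b\Big)u\Ric+\Lambda\,\frac yt\,u\Ric-2\n_{\n u}\Ric .
\]
Pair this with $h$, after cutting off $\Ric$ near $t=b/2$. The cut--off makes an
error $O((1+\Lambda)e^{-cN})$. The second term on the right has norm
$O(\Lambda/N)$. The third has norm $O(\Lambda^{1/2}/N)$, and it is pointwise
orthogonal to $\Ric$ because $|\Ric|$ depends only on $t$. Hence, by Step 1,
\[
\Big|\varpi-\Lambda+\frac2b\Big|
\leq C\frac\Lambda N+o(1)\frac{\Lambda^{1/2}}N+Ce^{-cN}.
\]
This gives first $\Lambda=O(1/N)$, and then
\[
\varpi=\frac{2}{b^2}\big(\ell(\ell+1)-b\big)+o(N^{-3/2}).
\]
By \eqref{eq:H}, $|\varpi|\geq\kappa N^{-3/2}$ for $N$ large.
\end{proof}

\subsection{The reduction on the closed manifold}

Take $\mathbf p$ from Lemma \ref{lem:high}, with $m$ to be fixed below. Cut off
$\mathbf l$ between $t=b/3$ and $t=b/4$, so that
$\mathbf p=\Phi_\zeta^*(\hat g,\hat\xi)$ for $t\leq b/4$. This makes an
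exponentially small error. Use $\Phi_\zeta$ to replace the end of $M$ by $D$. We
obtain a closed manifold $\widetilde M$ and a $G$--invariant pair
$(\tilde g,\tilde\xi)$ with
\begin{equation}\label{eq:tilde}
\cS(\tilde g,\tilde\xi)=\nu(\lambda)Z+O(N^{-m}).
\end{equation}
On $\widetilde M$ we use the ordinary H\"older norms of $\tilde g$. Its curvature
is at most $N^C$ in these norms. On $\{t\leq2b\}\subset M$, the ordinary norms and
those of $\cX$ and $\cY$ agree up to factors $N^C$. The exponents $C$ that appear
below do not depend on $m$.

\begin{proposition}\label{prop:closed}
Assume \eqref{eq:H}, and fix $m_1$. For $N$ large and $\lambda\in I$ there is a
smooth pair $(g',\xi')$ on $\widetilde M$ with $\cS(g',\xi')=\tilde\nu(\lambda)Z$.
The function $\tilde\nu$ is continuous, and $|\tilde\nu-\nu|\leq N^{-m_1}$.
\end{proposition}

\begin{proof}
We first construct a right inverse of norm at most $N^C$, from $C^{0,1/2}$ to
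$C^{2,1/2}\times\R^2$, for
\[
\mathbb P(h,\gamma,\nu')=P_{\tilde g,\tilde\xi}h+\tfrac\gamma2\Lie_{Y_1}\tilde g-\nu'Z .
\]
Let $S$ have norm one. Extend $\chi(y)$ by $1$ over the rest of $\widetilde M$, and
regard $\chi(y)S$ as a compactly supported tensor on $M$. Lemma \ref{lem:red}(i)
solves the linear problem for $(\hat g,\hat\xi)$ with this right--hand side. Call
the solution $(h_1,\gamma,\nu')$. Its norm is at most $N^C$.

For $y\geq2$ the two pairs differ by an element of $\cB^0$. So
\[
S_2=S-\mathbb P(\chi(y)h_1,\gamma,\nu')
\]
is supported in $D$, and it is $O(N^Ce^{-3y/4})$ in the local H\"older norms. In
particular, its norm in $L^2(D',e^y)$ is at most $N^C$.

Solve $P_{\mathbf p}h_2=S_2$ on $D'$ by Lemma \ref{lem:gap}. Interior estimates
give $h_2=O(N^Ce^{-y/2})$ in the local $C^{2,1/2}$ norms, away from the boundary.
Let $\psi(t)$ vanish for $t\leq3b/5$ and equal $1$ for $t\geq2b/3$. Then
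\[
S-\mathbb P(\chi(y)h_1+\psi h_2,\gamma,\nu')=(1-\psi)S_2-[P_{\mathbf p},\psi]h_2 .
\]
The right--hand side is supported in $\{y\geq b/3\}$, so it is $O(N^Ce^{-b/6})$. A
Neumann series gives the right inverse.

By \eqref{eq:exp} and \eqref{eq:tilde}, the equation
\[
\cS(\tilde g+h,\tilde\xi+\gamma Y_1-W)=(\nu+\nu')Z
\]
has the form $\mathbb P(h,\gamma,\nu')=O(N^{-m})$ plus quadratic terms, whose
coefficients are at most $N^C$. For $m$ large, the contraction principle gives a
solution of norm at most $N^{C-m}\leq N^{-m_1}$. It is smooth by elliptic
regularity. Every step of the construction is continuous in $\lambda$, after the
manifolds are identified by diffeomorphisms that depend continuously on $\lambda$.
So $\tilde\nu=\nu+\nu'$ is continuous.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{th:compact}]
Choose $m_1$ larger than the exponent in \eqref{eq:sign}. Then $\tilde\nu$ changes
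sign on $I$, so it has a zero. At this zero, Proposition \ref{prop:closed} gives a
shrinking soliton on $\widetilde M$. It is a gradient soliton by \cite{Pe}.

We identify $\widetilde M$. The circle acts freely outside $N+1$ isolated fixed
points and one fixed sphere, whose normal Euler number is $\pm(N-1)$. The orbit
space is a closed three--ball. Since there are fixed points, $\widetilde M$ is
simply connected. Its Euler characteristic is that of the fixed set, namely $N+3$.
The $G$--signature theorem, applied to the involution in the circle, gives
$\sign\widetilde M=\pm(N-1)$.

A closed simply connected four--manifold with an effective circle action is
diffeomorphic to a connected sum of copies of $\CP^2$, $\overline{\CP}{}^2$ and
$S^2\times S^2$. This is Fintushel's theorem \cite{Fi}, combined with the
Poincar\'e conjecture. If the signature is not zero, each $S^2\times S^2$ can be
replaced by $\CP^2\#\overline{\CP}{}^2$. So $\widetilde M$, suitably oriented, is
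$\CP^2\#N\overline{\CP}{}^2$.

For $N\geq10$ this manifold has no Einstein metric, by the Hitchin--Thorpe
inequality. A closed K\"ahler gradient shrinking soliton of complex dimension two
is a del Pezzo surface, so it has $b_2\leq9$. Finally, the only closed simply
connected product in dimension four is $S^2\times S^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:open}]
By \eqref{eq:sign} there is $\lambda\in I$ with $\nu(\lambda)=0$. Then $\hat g$ is
a complete shrinking soliton on $M$. Its curvature decays quadratically, so it is
a gradient soliton by \cite{Na}. The equation gives $\n_Yh=O(1/r)$ at infinity.
Hence $h$ converges along rays, and by Lemma \ref{lem:red}(ii) the metric is
smoothly asymptotic to a cone over $S^3/\Z_{N-1}$.

The orbit space of $M$ is $\R^3$, and there are $N+1$ fixed points. So $M$ is
simply connected and $b_2(M)=N$. By \cite{CDS}, a complete non--compact K\"ahler
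gradient shrinking soliton of complex dimension two whose scalar curvature tends
to zero is either flat $\mathbb C^2$ or the example of \cite{FIK}, which has
$b_2=1$. Thus $\hat g$ is not K\"ahler.
\end{proof}

\begin{remark}
Condition \eqref{eq:H} is used only in Lemma \ref{lem:gap}. We do not know whether
Theorem \ref{th:compact} holds for the resonant values of $N$. The compactness
arguments give no explicit value of $N_0$.
\end{remark}

\end{document}
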